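\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Cat}{\mathcal{A}}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\proj}{\mathsf{proj}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\field}{\Bbbk}
\newcommand{\textdef}[1]{\textit{\textbf{#1}}}

\title[Jordan--H\"older--Schreier objects and the Heisenberg relation]{Commutators of Jordan--H\"older--Schreier objects and the Heisenberg relation for affiliated operators}
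\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every operator affiliated with a von Neumann algebra of type II$_1$ is a single commutator of affiliated operators. The case of the identity answers the question of Kadison and Liu on the Heisenberg relation in Murray--von Neumann algebras. We also prove that every invertible affiliated operator is a single multiplicative commutator, and that every nonzero multilinear polynomial is surjective on the algebra of affiliated operators. The proofs extend inductions from linear algebra to infinite chains of subobjects, with the continuity axioms of Hanson and Rock in place of finite length. They use no trace or dimension function. In particular, both commutator theorems hold for all continuous rings of type II over an arbitrary field.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

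A basic theorem of linear algebra says that a square matrix over a field is a commutator $xy-yx$ exactly when its trace is zero \cite{Shoda,AM}. Likewise, apart from small exceptions, an invertible matrix is a commutator $xyx^{-1}y^{-1}$ exactly when its determinant is one \cite{Thompson}. Both theorems depend on finite length. The trace and the determinant are read off from the composition factors of the associated module over a polynomial ring. In the other direction, one splits off one line at a time and pushes the obstruction into the last diagonal entry \cite{Fillmore,Sourour}.

In this paper, we carry out such inductions along chains which have no last step. The framework comes from Hanson and Rock \cite{HR}, who showed that the Jordan--H\"older theorem does not need finite length. It is enough that the lattice of subobjects satisfy two continuity axioms, (AB5) and (AB5$^*$), which allow one to pass to the limit of a chain from either side. A nonzero object satisfying these axioms may have no composition factors at all, so that the trace has nowhere to sit. We show that, in the presence of complements and away from the commutative case, every obstruction to being a commutator then disappears.

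\subsection{Motivation}

Our main motivation is the Heisenberg relation $QP-PQ=i\cdot 1$. It has no bounded solutions, and its familiar unbounded solutions do not lie in any algebra of closed operators of the following kind. For a finite von Neumann algebra $\M$, the closed densely defined operators affiliated with $\M$ form a $*$-algebra $\U(\M)$, called the \textdef{Murray--von Neumann algebra} of $\M$. Kadison and Liu \cite{KL} showed that the relation has no self-adjoint solutions in $\U(\M)$, and asked whether it has any solutions when $\M$ is of type II$_1$. Further non-existence results, under additional hypotheses on $P$ and $Q$, appear in \cite{BSZ,Nayak}. In the positive direction, Kadison, Liu, and Thom \cite{KLT} wrote the identity as a sum of two commutators. To our knowledge, the question of whether one commutator suffices has remained open.

A second motivation is the structure of von Neumann's continuous rings \cite{vN}. Bernard and Schneider \cite{BS} proved that the unit group of a non-discrete irreducible continuous ring has finite commutator width. We show that the width is one.

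\subsection{Organization and Main Results}

Section~\ref{sec:background} recalls the axioms of \cite{HR} and defines \textdef{diffuse} categories (Definition~\ref{def:diffuse}). The finitely generated projective $\U(\M)$-modules form such a category when $\M$ is of type II$_1$, and so do those over a continuous ring of type II. In Section~\ref{sec:chains}, we use the two continuity axioms to develop a calculus of infinite matrices. Section~\ref{sec:heisenberg} contains our first main result.

\begin{thm}[Corollary~\ref{cor:weyl}]\label{thm:intro:weyl}
Let $X$ be a nonzero object of a diffuse category over a field $\field$. Then $\End(X)$ contains, as a unital subalgebra, the division ring of fractions of the Weyl algebra $\field\langle x,y\rangle/(yx-xy-1)$. In particular, if $\M$ is of type II$_1$, then there exist $P,Q\in\U(\M)$ with $QP-PQ=i\cdot 1$.
\end{thm}

In Section~\ref{sec:commutators}, we reduce arbitrary endomorphisms to central ones, along a chain of subobjects of length $\omega+1$. This gives the following.

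\begin{thm}[Theorems~\ref{thm:additive} and~\ref{thm:multiplicative}]\label{thm:intro:comm}
Let $X$ be an object of a diffuse category over any field.
\begin{enumerate}
\item Every endomorphism of $X$ has the form $yx-xy$ with $x,y\in\End(X)$.
\item Every automorphism of $X$ has the form $xyx^{-1}y^{-1}$ for automorphisms $x,y$ of $X$.
\end{enumerate}
\end{thm}

The L'vov--Kaplansky conjecture predicts that the image of a multilinear polynomial on a matrix algebra is a vector space. We prove a strong form of its continuous analog.

\begin{thm}[Theorem~\ref{thm:multilinear}]\label{thm:intro:multi}
Let $X$ be an object of a diffuse category over a field $\field$ of characteristic zero. Then every nonzero multilinear noncommutative polynomial over $\field$ is surjective on $\End(X)$.
\end{thm}

Finally, in Section~\ref{sec:examples}, we show that these properties characterize type II$_1$ among finite von Neumann algebras, and we give non-examples. One computation with generic matrices is deferred to the appendix.

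\subsection{Related work and sources of the arguments}

Lemma~\ref{lem:glue}, Lemma~\ref{lem:finite}, and Proposition~\ref{prop:chain} adapt arguments from Sections~5.2, 6.4, and~7.2 of \cite{HR}, respectively. The second of these goes back to von Neumann \cite{vN}. The tiling in Section~\ref{sec:heisenberg} is a linear version of the F\o lner tilings with which Elek \cite{Elek} embedded amenable group algebras in continuous rings. The two normal forms in Section~\ref{sec:commutators} are infinite versions of those of Fillmore \cite{Fillmore} and Sourour \cite{Sourour}, and we pass from them to commutators by the classical use of Sylvester equations. Theorem~\ref{thm:intro:multi} also relies on a result of Vitas \cite{Vitas} about the Weyl algebra.

\section{Background}\label{sec:background}

Throughout, $\field$ is a field and $\Cat$ is a well-powered $\field$-linear abelian category.

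\subsection{Subobjects and the continuity axioms}

The subobjects of an object $X$ form a modular lattice $\Sub(X)$, with order $\leq$, sum $\vee$, and intersection $\wedge$. Taking images under a morphism preserves suprema, since it is left adjoint to taking preimages. A sequence of subobjects is \textdef{independent} if all of its finite sums are direct. We write $Y\lesssim X$ if $Y$ is isomorphic to a subobject of $X$.

\begin{definition}[{\cite[Section~4.1]{HR}}]
An object $X$ is \textdef{weakly Jordan--H\"older--Schreier} (or \textdef{weakly JHS}) if $\Sub(X)$ is complete and the following hold for all $W\in\Sub(X)$.
\begin{itemize}
\item[(AB5)] $W\wedge\bigvee\Delta=\bigvee_{Y\in\Delta}(W\wedge Y)$ for every upward directed $\Delta\subseteq\Sub(X)$.
\item[(AB5$^*$)] $W\vee\bigwedge\Delta=\bigwedge_{Y\in\Delta}(W\vee Y)$ for every downward directed $\Delta\subseteq\Sub(X)$.
\end{itemize}
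\end{definition}

\begin{definition}\label{def:diffuse}
We call $\Cat$ \textdef{diffuse} if it satisfies the following.
\begin{itemize}
\item[(D1)] Every object is weakly JHS.
\item[(D2)] Every short exact sequence splits.
\item[(D3)] For every $X\neq0$ there exists $Y\neq0$ with $Y\oplus Y\lesssim X$.
\end{itemize}
\end{definition}

\begin{remark}\label{rem:dual}\
\begin{enumerate}
\item By (D2), we have $Y\lesssim X$ if and only if $Y$ is a quotient of $X$. Since $\Sub(X)$ is replaced by its opposite in $\Cat^{op}$, the opposite of a diffuse category is diffuse.
\item By (D2), if $P\wedge W=0$ in $\Sub(X)$, then $P$ has a complement containing $W$.
\item By (D3), there are no simple objects. Thus every composition series in the sense of \cite{HR} has an empty multiset of composition factors.
\end{enumerate}
\end{remark}

\subsection{Affiliated operators and continuous rings}

For a (von Neumann) regular ring $Q$, let $\proj(Q)$ be the category of finitely generated projective right $Q$-modules. It is abelian and satisfies (D2). Moreover, $\End(Q)=Q$, and $\Sub(Q^n)$ is the lattice of principal right ideals of $M_n(Q)$; see \cite[Chapters~1--2]{Goodearl}.

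By a \textdef{continuous ring of type II} we mean a regular, left and right self-injective ring in which $eQe$ is not abelian for any idempotent $e\neq0$. Here a regular ring is abelian if its idempotents are central. This class includes the non-discrete irreducible continuous rings of von Neumann, which are algebras over their centers \cite[Chapter~13]{Goodearl}.

\begin{proposition}\label{prop:examples}
The category $\proj(Q)$ is diffuse in each of the following cases.
\begin{enumerate}
\item $Q=\U(\M)$ for a von Neumann algebra $\M$ of type II$_1$, and $\field=\mathbb{C}$.
\item $Q$ is a $\field$-algebra which is a continuous ring of type II.
\end{enumerate}
\end{proposition}

\begin{proof}
Every object is a subobject of some $Q^n$, so (D1) need only be checked for these.

(1) The ring $\U(\M)$ is regular, and $\Sub(Q^n)$ is the projection lattice of the finite von Neumann algebra $M_n(\M)$; see \cite[Chapter~8]{Luck}. This lattice is complete, modular, and orthocomplemented. Every such lattice satisfies (AB5) and (AB5$^*$) by \cite{Kaplansky}. Axiom (D3) holds because every projection in an algebra of type II$_1$ is a sum of two equivalent orthogonal projections.

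(2) The ring $M_n(Q)$ is regular and self-injective on both sides. Hence its lattices of principal right ideals and of principal left ideals are complete and satisfy (AB5) \cite[Chapter~13]{Goodearl}. The two lattices are anti-isomorphic, which gives (D1). Every nonzero object contains a copy of some $eQ\neq0$. As $eQe$ is not abelian, $eQ$ contains a direct sum of two isomorphic nonzero principal right ideals \cite[Chapter~3]{Goodearl}. This gives (D3).
\end{proof}

\section{Chains and Infinite Matrices}\label{sec:chains}

From here until the end of Section~\ref{sec:commutators}, the category $\Cat$ is diffuse. In this section, we collect the consequences of the continuity axioms which replace finite length.

\subsection{Gluing and finiteness}

\begin{lemma}\label{lem:glue}
Let $X_1\leq X_2\leq\cdots$ have supremum $X$, and let $f_n:X_n\to Y$ satisfy $f_{n+1}|_{X_n}=f_n$. Then there is a unique $f:X\to Y$ extending every $f_n$. If every $f_n$ is a monomorphism, then so is $f$.
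\end{lemma}

\begin{proof}
Let $\Gamma\leq X\oplus Y$ be the supremum of the graphs of the $f_n$. By (AB5), we have $\Gamma\wedge(0\oplus Y)=0$. The image of $\Gamma$ in $X$ is $\bigvee X_n=X$. Thus $\Gamma$ is the graph of an extension $f$. The kernel of the difference of two extensions contains every $X_n$, which gives uniqueness. Lastly, $\ker f=\bigvee(\ker f\wedge X_n)$ by (AB5).
\end{proof}

\begin{lemma}\label{lem:finite}\
\begin{enumerate}
\item If $W_1,W_2,\ldots$ are independent subobjects of $X$ and $T\lesssim W_n$ for all $n$, then $T=0$.
\item Every monomorphism $f:X\to X$ is an automorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose monomorphisms $\theta_n:T\to W_n$, with images $T_n$. Denote
\[
F_n=\bigvee_{i<n}T_i,\qquad E_n=\bigvee_{i\geq n}T_i,\qquad K=\bigvee_i\im(\theta_i-\theta_{i+1}).
\]
The summation map $F_{n+1}\cong T^n\to T$ is monic on $T_1$ and kills $\im(\theta_i-\theta_{i+1})$ for $i<n$. Hence $T_1\wedge K=0$ by (AB5). Independence and (AB5) also give $F_n\wedge E_n=0$. Therefore $E=\bigwedge E_n$ satisfies $E=E\wedge\bigvee F_n=\bigvee(E\wedge F_n)=0$. Now $T_1\leq K\vee E_n$ for all $n$, since $\im(\theta_1-\theta_n)\leq K$. By (AB5$^*$), we obtain $T_1\leq K\vee E=K$. Thus $T_1=0$.

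(2) Write $X=T\oplus f(X)$. Then $T,f(T),f^2(T),\ldots$ are independent, so $T=0$ by (1).
\end{proof}

\begin{lemma}\label{lem:roots}
For every object $X$ and every $n\geq1$, there exists $Y$ with $X\cong Y^n$.
\end{lemma}

\begin{proof}
Let $\sigma:(X^n)^n\to X$ be the map whose restriction to the $i$-th summand is the $i$-th projection. By (AB5) and Zorn's lemma, there is a maximal $Y\leq X^n$ with $Y^n\wedge\ker\sigma=0$. Let $X'$ be a complement of $\sigma(Y^n)$ in $X$. If $X'\neq0$, then repeated use of (D3) gives a monomorphism $(Y')^n\to X'$ with $Y'\neq0$. Its $n$ components define a map $Y'\to X^n$. The resulting map $Y\oplus Y'\to X^n$ has the property that the composite $(Y\oplus Y')^n\to(X^n)^n\xrightarrow{\sigma}X$ is monic. This contradicts maximality, so $X=\sigma(Y^n)\cong Y^n$.
\end{proof}

\subsection{Decompositions obtained from chains}

Let $J=\{1<2<\cdots<\infty\}$.

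\begin{definition}
A \textdef{decomposition} of $X$ is a family of objects $(P_j)_{j\in J}$ with morphisms $\iota_j:P_j\to X$ and $\pi_j:X\to P_j$ such that $\pi_j\iota_j=1$, $\pi_i\iota_j=0$ for $i\neq j$, the $\iota_j$ make $X$ a coproduct, and the $\pi_j$ make $X$ a product. For finite $j$ we denote $S_j=P_1\oplus\cdots\oplus P_j\leq X$, with $S_0=0$.
\end{definition}

This notion is self-dual. Given a decomposition, the assignment $b\mapsto(b_{ij})=(\pi_ib\iota_j)$ is a bijection from $\End(X)$ to the set of \emph{all} matrices with $b_{ij}\in\Hom(P_j,P_i)$. If $w=\diag(w_j)$, then $w\iota_j=\iota_jw_j$ and $\pi_iw=w_i\pi_i$. Thus products with diagonal matrices are computed entry by entry. Note also that $\bigvee_j(S_j\oplus P_\infty)=X$, because the quotient by this supremum kills every $\iota_j$.

\begin{proposition}\label{prop:chain}
Let $X=Y_0\geq Y_1\geq\cdots$ with $Y_{j-1}=P_j\oplus Y_j$, and let $P_\infty=\bigwedge Y_j$. Then the inclusions of the $P_j$, $j\in J$, extend to a decomposition of $X$. For finite $j$, the map $\pi_j$ is the projection along $S_{j-1}\oplus Y_j$.
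\end{proposition}

\begin{proof}
We have $X=S_j\oplus Y_j$ for all finite $j$. Let $S=\bigvee S_j$. By (AB5) and (AB5$^*$), respectively,
\[
S\wedge P_\infty=\bigvee(S_j\wedge P_\infty)=0\qquad\text{and}\qquad S\vee P_\infty=\bigwedge(S\vee Y_j)=X.
\]
Let $\pi_\infty$ be the projection onto $P_\infty$ along $S$. The chain $(S_j\oplus P_\infty)_j$ has supremum $X$, so $X$ is the coproduct by Lemma~\ref{lem:glue}. The map $(\pi_1,\ldots,\pi_j,\pi_\infty)$ is an epimorphism onto $S_j\oplus P_\infty$ with kernel $S\wedge Y_j$. These kernels form a chain with infimum $S\wedge P_\infty=0$. Hence $X$ is the product by Lemma~\ref{lem:glue} applied in $\Cat^{op}$.
\end{proof}

\subsection{Triangular endomorphisms}

\begin{definition}
A family $w_j\in\End(P_j)$, $j\in J$, is \textdef{separated} if for each finite $j$ there exists $p_j\in\field[t]$ such that $p_j(w_j)=0$ and $p_j(w_i)$ is invertible for all $i\in J\setminus\{j\}$.
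\end{definition}

Conjugating the members of a separated family gives a separated family. So does inverting them, when they are invertible, as one sees by reversing the polynomials.

\begin{lemma}\label{lem:sylvester}\
\begin{enumerate}
\item Let $u\in\End(U)$, $v\in\End(V)$, and $p\in\field[t]$. If one of $p(u),p(v)$ is zero and the other is invertible, then $b\mapsto ub-bv$ is a bijection of $\Hom(V,U)$.
\item Let $(P_j)_{j\in J}$ be objects. Suppose $x_\infty\in\End(P_\infty)$ is such that $p(x_\infty)$ is invertible for all $0\neq p\in\field[t]$. Then $x_\infty$ extends to a separated family of automorphisms $(x_j)_{j\in J}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The operators $\lambda(b)=ub$ and $\mu(b)=bv$ commute. The operator $p(\lambda)-p(\mu)$ is bijective, and it is the product of $\lambda-\mu$ and a polynomial in $\lambda$ and $\mu$.

(2) Choose distinct monic irreducible polynomials $p_1,p_2,\ldots$ different from $t$. By Lemma~\ref{lem:roots}, each $P_j$ is a $(\deg p_j)$-th power. Let $x_j$ act by the companion matrix of $p_j$.
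\end{proof}

Given a decomposition, we call $b$ \textdef{upper triangular} if $b_{ij}=0$ for $i>j$, and \textdef{lower triangular} if $b_{ij}=0$ for $i<j$.

\begin{proposition}\label{prop:triangular}
Let $b$ be upper or lower triangular, with diagonal entries $w_j$.
\begin{enumerate}
\item If every $w_j$ is invertible, then $b$ is invertible.
\item If $(w_j)$ is separated, then $b$ is conjugate to $w=\diag(w_j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By duality, we may assume that $b$ is upper triangular. Then $b$ preserves each $S_j$, and $\pi_\infty b=w_\infty\pi_\infty$.

(1) The restriction of $b$ to $S_j$ is a finite triangular matrix, so it is invertible. It follows that $b$ is monic on $S_j\oplus P_\infty$. Now apply Lemmas~\ref{lem:glue} and~\ref{lem:finite}(2).

(2) For finite $j$, write $b\iota_j=\iota_jw_j+\nu_j$ with $\nu_j:P_j\to S_{j-1}$. Since $p_j(b)$ is invertible on $S_{j-1}$, Lemma~\ref{lem:sylvester}(1) gives $s_j:P_j\to S_{j-1}$ with $bs_j-s_jw_j=-\nu_j$. Define $g$ by $g\iota_j=\iota_j+s_j$ and $g\iota_\infty=\iota_\infty$. It is invertible by (1). The conjugate $b'=g^{-1}bg$ satisfies $b'\iota_j=\iota_jw_j$ for finite $j$, and $\pi_\infty b'=w_\infty\pi_\infty$. Hence $b'=w+\nu\pi_\infty$ for some $\nu:P_\infty\to X$ with $\pi_\infty\nu=0$.

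As $X$ is a product, Lemma~\ref{lem:sylvester}(1) lets us solve $ws-sw_\infty=-\nu$ one component at a time, with $s:P_\infty\to X$ and $\pi_\infty s=0$. Then $1+s\pi_\infty$ is invertible, and $b'(1+s\pi_\infty)=(1+s\pi_\infty)w$.
\end{proof}

\section{The Heisenberg Relation}\label{sec:heisenberg}

In this section, we realize central elements as commutators. To treat the additive and multiplicative cases together, we work with a family of algebras.

\subsection{Tilings of quantum Weyl algebras}

Let $R$ be a commutative ring, $q\in R^\times$, and $h\in R$. Denote
\[
A=A_{q,h}=R\langle x,y\rangle/(yx-qxy-h).
\]
This is an Ore extension of $R[x]$, so the monomials $x^iy^j$ form an $R$-basis. We order them lexicographically by $(i,j)$, which defines leading monomials and leading coefficients. Each use of the relation either swaps an $x$ and a $y$ or deletes one of each. Therefore
\begin{equation}\label{eqn:product}
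x^iy^j\cdot x^{i'}y^{j'}\ \in\ q^{ji'}x^{i+i'}y^{j+j'}+\sum_{l\geq1}R\,x^{i+i'-l}y^{j+j'-l},
\end{equation}
where only nonnegative exponents occur. Let $V(m)$ be the span of the $x^iy^j$ with $i,j<m$, and let $T_m=\{1,x^m,y^m,x^my^m\}$.

\begin{lemma}\label{lem:tiling}
Let $0\leq s<m$.
\begin{enumerate}
\item $V(m)V(m')\subseteq V(m+m'-1)$ for $m'\geq1$, and $V(m-s)\,t\subseteq V(2m-s)$ for $t\in T_m$.
\item The products $wt$, for $w$ a monomial of $V(m)$ and $t\in T_m$, form a basis of $V(2m)$.
\item If the leading coefficient of $r\in V(s+1)$ is a unit, then left multiplication by $r$ is a split injection $V(m-s)\to V(m)$ of $R$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate from \eqref{eqn:product}. In (2), the leading monomials of the $wt$ run once through the monomials of $V(2m)$, and the leading coefficients are units. In (3), the elements $rw$, for $w$ a monomial, have distinct leading monomials and unit leading coefficients. Projecting onto the span of these leading monomials gives an invertible triangular matrix.
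\end{proof}

\subsection{Representations on objects of a diffuse category}

The point of the next proof is that the algebra acts on the left while the tiles in Lemma~\ref{lem:tiling}(2) are translates on the right. The partial actions on the spaces $V(2^n)$ are therefore compatible with one another.

\begin{theorem}\label{thm:weyl}
Let $Z$ be an object and $R$ a subring of the center of $\End(Z)$. Let $q\in R^\times$ and $h\in R$. Then there is an $R$-algebra homomorphism $\rho:A_{q,h}\to\End(Z)$ such that $\rho(r)$ is invertible whenever the leading coefficient of $r$ is a unit.
\end{theorem}

\begin{proof}
Set $Z_0=Z$. Using Lemma~\ref{lem:roots}, choose objects $Z_n$ and morphisms $\theta_t:Z_{n+1}\to Z_n$, for $t\in T_{2^n}$, which exhibit $Z_n$ as $Z_{n+1}^4$. (We suppress $n$ from the notation $\theta_t$.) Regard $\Hom(Z_n,Z)$ as an $R$-module by composition. By Lemma~\ref{lem:tiling}(2), we may define $R$-linear maps $\varphi_n:V(2^n)\to\Hom(Z_n,Z)$ recursively by
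\begin{equation}\label{eqn:phi}
\varphi_0(1)=1_Z,\qquad\varphi_{n+1}(wt)=\varphi_n(w)\,\theta_t\qquad(w\in V(2^n),\ t\in T_{2^n}).
\end{equation}

We claim that $\varphi_n$ takes every basis of $V(2^n)$ to a family exhibiting $Z$ as a direct sum of $4^n$ copies of $Z_n$. Suppose this holds for one basis. A central element $c\in R$ then corresponds to a scalar matrix in $\End(Z)\cong M_{4^n}(\End(Z_n))$. So there is a ring homomorphism $c\mapsto c_n$ from $R$ to $\End(Z_n)$ with $c\,\varphi_n(w)=\varphi_n(w)\,c_n$ for all $w$. Matrices over $R$ thus act on powers of $Z_n$, and the claim holds for every basis. It now follows for all $n$ by induction, using \eqref{eqn:phi}.

Fix $s\geq0$. For $2^n>s$, let $D_n^s\leq Z$ be the sum of the images of the $\varphi_n(w)$ with $w\in V(2^n-s)$. By \eqref{eqn:phi} and Lemma~\ref{lem:tiling}(1), we have $D_n^s\leq D_{n+1}^s$. We next show that
\begin{equation}\label{eqn:exhaust}
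\bigvee_nD_n^s=Z.
\end{equation}
The quotient $Z/D_n^s$ is a sum of $4^n-(2^n-s)^2\leq2^{n+1}s$ copies of $Z_n$. Given $l\geq1$, we have $2^{n+1}s\leq4^{n-l}$ for large $n$, and then $Z/D_n^s\lesssim Z_n^{4^{n-l}}\cong Z_l$. Hence $T=Z/\bigvee_nD_n^s$ satisfies $T\lesssim Z_l$ for every $l\geq1$. Since $Z_l\oplus Z_l\lesssim Z_{l-1}$, the object $Z$ contains independent copies of $Z_1,Z_2,\ldots$. So $T=0$ by Lemma~\ref{lem:finite}(1), which proves \eqref{eqn:exhaust}.

Now let $r\in V(s+1)$. Define $\rho_n(r):D_n^s\to Z$ by
\[
\rho_n(r)\,\varphi_n(w)=\varphi_n(rw)
\]
for monomials $w\in V(2^n-s)$. By $R$-linearity, the same formula holds for all $w\in V(2^n-s)$. For such $w$ and $t\in T_{2^n}$,
\[
\rho_{n+1}(r)\,\varphi_n(w)\,\theta_t=\rho_{n+1}(r)\,\varphi_{n+1}(wt)=\varphi_{n+1}(rwt)=\varphi_n(rw)\,\theta_t.
\]
Thus $\rho_{n+1}(r)$ extends $\rho_n(r)$. By \eqref{eqn:exhaust} and Lemma~\ref{lem:glue}, these maps have a unique common extension $\rho(r)\in\End(Z)$.

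By uniqueness, $\rho(r)$ does not change when $s$ is increased, $\rho$ is $R$-linear, and $\rho(1)=1$. If $r,r'\in V(s+1)$ and $w\in V(2^n-2s)$, then $r'w\in V(2^n-s)$, and so
\[
\rho(r)\rho(r')\varphi_n(w)=\varphi_n(rr'w)=\rho(rr')\varphi_n(w).
\]
Hence $\rho(r)\rho(r')$ and $\rho(rr')$ agree on every $D_n^{2s}$, and therefore on $Z$.

Finally, suppose that the leading coefficient of $r$ is a unit. Then each $\rho_n(r)$ is monic by Lemma~\ref{lem:tiling}(3). So $\rho(r)$ is invertible by Lemmas~\ref{lem:glue} and~\ref{lem:finite}(2).
\end{proof}

\begin{corollary}[Theorem~\ref{thm:intro:weyl}]\label{cor:weyl}
Let $D$ be the division ring of fractions of the Weyl algebra over $\field$. For every object $Z\neq0$, there is a unital embedding $D\to\End(Z)$ of $\field$-algebras. In particular, the Heisenberg relation has a solution in $\U(\M)$ for every $\M$ of type II$_1$.
\end{corollary}

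\begin{proof}
Take $R=\field$ and $q=h=1$. The Weyl algebra is a noetherian domain, and $\rho$ inverts all of its nonzero elements. Thus $\rho$ extends to $D$. For the last statement, use Proposition~\ref{prop:examples}(1) and set $Q=i\rho(y)$ and $P=\rho(x)$.
\end{proof}

\section{Commutators and Multilinear Polynomials}\label{sec:commutators}

In this section, we bring an arbitrary endomorphism into a form in which only one diagonal entry is nontrivial, and that entry is central. We then deduce the remaining main results.

\subsection{Moved subobjects}

\begin{definition}
Let $c\in\End(Y)$. A subobject $P\leq Y$ is \textdef{moved} by $c$ if the map $(1,c):P\oplus P\to Y$ is a monomorphism.
\end{definition}

\begin{lemma}\label{lem:moved}
Let $c\in\End(Y)$.
\begin{enumerate}
\item If $c$ is not central in $\End(Y)$, then $c$ moves some nonzero subobject.
\item There is a maximal subobject $P$ moved by $c$. For any such $P$, every subobject $P'$ moved by $c$ satisfies $P'\lesssim P^4$.
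\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose first that $c$ preserves every subobject. Write $Y=N\oplus N$. Then $c=\diag(c_1,c_2)$. Since $c$ preserves the graph of each $g\in\End(N)$, we have $c_2g=gc_1$ for all $g$. Thus $c_1=c_2$ is central in $\End(N)$, and $c$ is central, contrary to assumption. So $c(W)\not\leq W$ for some $W$. Let $P\neq0$ be a complement of $W\wedge c^{-1}(W)$ in $W$. The map $P\to Y/W$ induced by $c$ is monic, and $P\leq W$. Hence $P$ is moved.

(2) A subobject $P$ is moved if and only if $P\oplus P$ meets the kernel of $(1,c):Y\oplus Y\to Y$ trivially. So a maximal one exists by (AB5) and Zorn's lemma.

Let $K\leq P'\oplus P'$ be the preimage of $P\vee c(P)$ under the monomorphism $(1,c)$. Then $K\lesssim P^2$. Let $W\leq P'$ be the sum of the two projections of $K$. It is a quotient of $K^2$, so $W\lesssim P^4$. Write $P'=W\oplus P''$. Since $K\leq W\oplus W$, the subobjects $P''\vee c(P'')$ and $P\vee c(P)$ meet trivially. Thus $P\oplus P''$ is moved, and maximality gives $P''=0$.
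\end{proof}

\subsection{Additive commutators}

\begin{proposition}\label{prop:diagonal}
For every $a\in\End(X)$, there is a decomposition of $X$ such that $a_{jj}=0$ for all finite $j$ and $a_{\infty\infty}$ is central in $\End(P_\infty)$.
\end{proposition}

\begin{proof}
Set $Y_0=X$. Suppose $X=S_{j-1}\oplus Y_{j-1}$ has been constructed. Let $a_{j-1}\in\End(Y_{j-1})$ be the restriction of $a$ followed by the projection along $S_{j-1}$. Choose a maximal $P_j\leq Y_{j-1}$ moved by $a_{j-1}$, and a complement $Y_j$ of $P_j$ in $Y_{j-1}$ containing $a_{j-1}(P_j)$. Proposition~\ref{prop:chain} gives a decomposition, and $a_{jj}=0$ for finite $j$ by the choice of $Y_j$.

Let $z=a_{\infty\infty}$, and let $P\leq P_\infty$ be moved by $z$. For each finite $j$, the composite of $(1,a_{j-1}):P\oplus P\to Y_{j-1}$ with $\pi_\infty$ is $(1,z)$. So $P$ is moved by $a_{j-1}$, and $P\lesssim P_j^4$ by Lemma~\ref{lem:moved}(2). The $P_j^4$ are independent in $X^4$, so $P=0$ by Lemma~\ref{lem:finite}(1). Thus $z$ is central by Lemma~\ref{lem:moved}(1).
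\end{proof}

\begin{theorem}[Theorem~\ref{thm:intro:comm}(1)]\label{thm:additive}
Every $a\in\End(X)$ has the form $yx-xy$.
\end{theorem}

\begin{proof}
Take a decomposition as in Proposition~\ref{prop:diagonal}. Apply Theorem~\ref{thm:weyl} to $P_\infty$, with $R$ the center of $\End(P_\infty)$, $q=1$, and $h=a_{\infty\infty}$. This gives $x_\infty,y_\infty$ such that $y_\infty x_\infty-x_\infty y_\infty=a_{\infty\infty}$ and $p(x_\infty)$ is invertible for all $0\neq p\in\field[t]$. Extend $x_\infty$ to a separated family by Lemma~\ref{lem:sylvester}(2), and let $x=\diag(x_j)$.

Define $y$ by its entries. Put $y_{\infty\infty}=y_\infty$ and $y_{jj}=0$ for finite $j$. For $i\neq j$, let $y_{ij}$ solve $y_{ij}x_j-x_iy_{ij}=a_{ij}$, which is possible by Lemma~\ref{lem:sylvester}(1). Then $yx-xy$ and $a$ have the same entries.
\end{proof}

\subsection{Multiplicative commutators}

\begin{proposition}\label{prop:LU}
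For every automorphism $a$ of $X$, there is a decomposition of $X$ and a factorization $a=LdU$ with the following properties. The maps $L$ and $U$ are lower and upper triangular, respectively, with identity diagonal entries. Moreover, $d=\diag(1,1,\ldots;z)$, where the entry $z$ at $\infty$ is a central unit of $\End(P_\infty)$.
\end{proposition}

\begin{proof}
Set $Y_0=X$ and $a_0=a$. Given an automorphism $a_{j-1}$ of $Y_{j-1}$, choose a maximal $P_j\leq Y_{j-1}$ which it moves. Then $P_j\wedge(a_{j-1}-1)(P_j)=0$, so $P_j$ has a complement $Y_j$ in $Y_{j-1}$ containing $(a_{j-1}-1)(P_j)$. On $P_j\oplus Y_j$, we can write
\begin{equation}\label{eqn:schur}
a_{j-1}=\begin{pmatrix}1&\beta_j\\ \gamma_j&\delta_j\end{pmatrix}
=\begin{pmatrix}1&0\\ \gamma_j&1\end{pmatrix}\begin{pmatrix}1&0\\0&a_j\end{pmatrix}\begin{pmatrix}1&\beta_j\\0&1\end{pmatrix},
\end{equation}
where $a_j=\delta_j-\gamma_j\beta_j$ is an automorphism of $Y_j$. Take the decomposition given by Proposition~\ref{prop:chain}. Extend $\beta_j$ and $\gamma_j$ by zero to endomorphisms of $X=S_{j-1}\oplus P_j\oplus Y_j$.

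For $j\geq0$, define $L_j,U_j\in\End(X)$ by
\[
L_j\iota_i=(1+\gamma_i)\iota_i\quad\text{and}\quad\pi_iU_j=\pi_i(1+\beta_i)\qquad\text{for }j<i<\infty,
\]
and by $L_j\iota_i=\iota_i$ and $\pi_iU_j=\pi_i$ for all other $i\in J$. These maps are lower and upper triangular with identity diagonal, so they are invertible by Proposition~\ref{prop:triangular}(1). Each is the direct sum of $1_{S_j}$ and an automorphism of $Y_j$. For $j<i$, we have $\gamma_j\gamma_i=0=\beta_i\beta_j$. Comparing columns and rows, respectively, gives
\[
L_{j-1}=(1+\gamma_j)L_j\qquad\text{and}\qquad U_{j-1}=U_j(1+\beta_j).
\]
Together with \eqref{eqn:schur}, this shows that
\[
d=L_j^{-1}\,(1_{S_j}\oplus a_j)\,U_j^{-1}
\]
does not depend on $j$. For every $j$, it is the direct sum of $1_{S_j}$ and an automorphism of $Y_j$. Hence $d=\diag(1,1,\ldots;z)$ for an automorphism $z$ of $P_\infty$, and $a=L_0dU_0$.

It remains to show that $z$ is central. Let $P\leq P_\infty$ be moved by $z$, and let $e:P\to Y_j$ be the restriction of $U_j^{-1}$. Since $\pi_\infty U_j=\pi_\infty$, the map $\pi_\infty e$ is the inclusion of $P$. Since $L_j\iota_\infty=\iota_\infty$, we have $a_je=L_jd|_P=z|_P$. Thus $\pi_\infty\circ(e,a_je)=(1,z)$ is monic, and $e(P)\cong P$ is moved by $a_j$. By Lemma~\ref{lem:moved}(2), $P\lesssim P_{j+1}^4$ for all $j\geq0$. Lemma~\ref{lem:finite}(1) gives $P=0$, and Lemma~\ref{lem:moved}(1) completes the proof.
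\end{proof}

\begin{theorem}[Theorem~\ref{thm:intro:comm}(2)]\label{thm:multiplicative}
Every automorphism $a$ of $X$ is a commutator of two automorphisms.
\end{theorem}

\begin{proof}
Write $a=LdU$ as in Proposition~\ref{prop:LU}. Apply Theorem~\ref{thm:weyl} to $P_\infty$, with $R$ the center of $\End(P_\infty)$, $q=z$, and $h=0$. We obtain automorphisms $x_\infty,y_\infty$ such that $y_\infty x_\infty=zx_\infty y_\infty$ and $p(x_\infty)$ is invertible for all $0\neq p\in\field[t]$. In particular,
\[
zx_\infty^{-1}=y_\infty^{-1}x_\infty^{-1}y_\infty.
\]
Extend $x_\infty$ to a separated family of automorphisms, let $x=\diag(x_j)$, and write $a=(Lx)(x^{-1}dU)$.

The first factor is lower triangular with diagonal $(x_j)$. The second is upper triangular with diagonal $(x_1^{-1},x_2^{-1},\ldots;zx_\infty^{-1})$, which is also separated. By Proposition~\ref{prop:triangular}(2) and the last display, the factors are conjugate to $x$ and to $x^{-1}$, respectively. Hence $a=b\cdot gb^{-1}g^{-1}$, with $b=Lx$ and $g$ an automorphism.
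\end{proof}

\subsection{Multilinear polynomials}

A multilinear polynomial in the noncommuting variables $t_1,\ldots,t_m,y$ has the form
\begin{equation}\label{eqn:f}
f=\sum_{u,v}c_{u,v}\,u\,y\,v,\qquad c_{u,v}\in\field,
\end{equation}
where $u,v$ are words such that $uv$ contains each of $t_1,\ldots,t_m$ exactly once.

We use the following theorem of Vitas \cite{Vitas}: if a unital algebra over a field of characteristic zero has a surjective inner derivation, then every nonzero multilinear polynomial is surjective on it. This applies to the Weyl algebra in characteristic zero, where $[y,x^{i+1}y^j]=(i+1)x^iy^j$.

\begin{theorem}[Theorem~\ref{thm:intro:multi}]\label{thm:multilinear}
Suppose that $\field$ has characteristic zero, and let $f\neq0$ be as in \eqref{eqn:f}. Then every $a\in\End(X)$ is a value of $f$.
\end{theorem}

\begin{proof}
Take a decomposition as in Proposition~\ref{prop:diagonal}, and let $z=a_{\infty\infty}$. By Corollary~\ref{cor:weyl}, there is a homomorphism $\rho:D\to\End(P_\infty)$. By the theorem of Vitas, there are $\mathbf r\in D^m$ and $r\in D$ with $f(\mathbf r,r)=1$.

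Let $n=m+1$, and choose tuples $B^1,B^2,\ldots\in M_n(\field)^m$ as in Lemma~\ref{lem:shifts}. For finite $j$, write $P_j=N_j^n$. Let $t_l\in\End(X)$ be the diagonal endomorphism which acts on $P_j$ by the $l$-th matrix of $B^j$, and on $P_\infty$ by $\rho(\mathbf r_l)$. For $y\in\End(X)$, the $(i,j)$-entry of $f(t_1,\ldots,t_m,y)$ is then $\Phi_{ij}(y_{ij})$, where
\[
\Phi_{ij}(b)=\sum c_{u,v}\;u(t|_{P_i})\,b\,v(t|_{P_j}).
\]

We claim that $\Phi_{ij}$ is a bijection of $\Hom(P_j,P_i)$ for $i\neq j$. If $i$ and $j$ are finite, it acts on $\Hom(N_j,N_i)^{n^2}$ by the matrix $F(B^i,B^j)$ of Lemma~\ref{lem:shifts}. If $i=\infty$, it acts on the $n$-th power of the left $D$-module $\Hom(N_j,P_\infty)$ by $G(B^j)$. If $j=\infty$, it acts on the $n$-th power of the left $D^{op}$-module $\Hom(P_\infty,N_i)$ by $G'(B^i)$. All of these matrices are invertible, which proves the claim.

Set $y_{ij}=\Phi_{ij}^{-1}(a_{ij})$ for $i\neq j$, $y_{jj}=0$ for finite $j$, and $y_{\infty\infty}=z\rho(r)$. As $z$ is central, $\Phi_{\infty\infty}(y_{\infty\infty})=z\,\rho(f(\mathbf r,r))=z$. Therefore $f(t_1,\ldots,t_m,y)=a$.
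\end{proof}

\section{Examples and Discussion}\label{sec:examples}

We now specialize the main results and examine their hypotheses.

\subsection{Finite von Neumann algebras and continuous rings}

\begin{corollary}
For a nonzero finite von Neumann algebra $\M$, the following are equivalent.
\begin{enumerate}
\item $\M$ is of type II$_1$.
\item The identity is a commutator in $\U(\M)$.
\item Every element of $\U(\M)$ is a commutator.
\item Every nonzero multilinear polynomial over $\mathbb C$ is surjective on $\U(\M)$.
\item Every invertible element of $\U(\M)$ is a multiplicative commutator.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:examples} and Theorems~\ref{thm:multiplicative} and~\ref{thm:multilinear}, (1) implies (4) and (5). Clearly (4)$\implies$(3)$\implies$(2). If (1) fails, then $\M$ has a summand of type I$_n$ for some $n$. So $\U(\M)$ has a direct factor $M_n(C)$, with $C$ a nonzero commutative $\mathbb C$-algebra. The trace of $1$ then rules out (2), and the determinant of $2\cdot1$ rules out (5).
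\end{proof}

In the same way, Proposition~\ref{prop:examples}(2) gives the following.

\begin{corollary}
Let $Q$ be an algebra over a field which is a continuous ring of type II, for instance a non-discrete irreducible continuous ring. Then every element of $Q$ is a commutator, and every element of $Q^\times$ is a commutator in $Q^\times$.
\end{corollary}

\begin{remark}
The operators we construct are in general unbounded, even when $a\in\M$. Our results therefore say nothing about commutators of elements of $\M$ itself, where the trace remains an obstruction.
\end{remark}

\subsection{Non-examples}

\begin{example}
Let $Q$ be the direct limit of the algebras $M_{2^n}(\mathbb C)$. Then $\proj(Q)$ satisfies (D2) and (D3), but the normalized trace shows that $1$ is not a sum of commutators. So the continuity axiom (D1) cannot be omitted. One can see its role in the proof of Theorem~\ref{thm:weyl}. At each finite stage, the relation holds only on $D_n^s$, and the trace is carried by the quotient $Z/D_n^s$. Continuity makes these quotients vanish in the limit.
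\end{example}

\begin{example}
The absence of composition factors is not sufficient by itself. The algebra $Q$ of measurable functions on $[0,1]$, modulo equality almost everywhere, is commutative. Yet $\proj(Q)$ satisfies (D1) and (D2) and has no simple objects. Similarly, the Igusa--Todorov category of representations of $\mathbb R$ satisfies (D1) and has no simple objects \cite[Section~6.3]{HR}, while its indecomposable objects have endomorphism ring $\field$.
\end{example}

\appendix
\section{Generic weighted shifts}

In this appendix, we supply the matrices used in Theorem~\ref{thm:multilinear}. We assume that $\field$ is infinite. A square matrix is called \textdef{monomial} if it has exactly one nonzero entry in each row and each column.

\subsection{Invertibility at generic points}

\begin{lemma}\label{lem:generic}
Let $E$ be a division $\field$-algebra, and let $H$ be a square matrix over a polynomial ring $E[\xi]$ in finitely many central variables. Grade $E[\xi]$ by the total degree in some subset of the variables. Suppose that the top homogeneous part of $H$ is a monomial matrix. Then there exists $0\neq g\in\field[\xi]$ such that $H(\xi_0)$ is invertible at every $\field$-point $\xi_0$ with $g(\xi_0)\neq0$.
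\end{lemma}

\begin{proof}
The ring $E[\xi]$ is a noetherian domain. Comparing top parts shows that $H$ is injective on column vectors, so $H$ is invertible over the division ring of fractions. Clearing denominators gives $HH'=s\cdot1$, with $H'$ a matrix over $E[\xi]$ and $0\neq s\in E[\xi]$. Take $g$ to be a nonzero coordinate of $s$ with respect to a $\field$-basis of $E$.
\end{proof}

\begin{lemma}\label{lem:shifts}
Let $f$ be as in \eqref{eqn:f}, and let $n=m+1$. Let $D$ be a division $\field$-algebra, and suppose $f(\mathbf r,r)\neq0$ for some $\mathbf r\in D^m$ and $r\in D$. For $B,B'\in M_n(\field)^m$, denote
\begin{align*}
F(B,B')&=\sum c_{u,v}\,u(B)\otimes v(B')^{\top}\in M_{n^2}(\field),\\
G(B)&=\sum c_{u,v}\,u(\mathbf r)\,v(B)^{\top}\in M_n(D),\\
G'(B)&=\sum c_{u,v}\,v(\mathbf r)\,u(B)\in M_n(D^{op}).
\end{align*}
Then there exist tuples $B^1,B^2,\ldots$ such that $G(B^j)$, $G'(B^j)$, and $F(B^i,B^j)$ are invertible for all $i\neq j$.
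\end{lemma}

\begin{proof}
Take variables $\xi=(\xi_{l,s})$, for $1\leq l\leq m$ and $s\in\mathbb Z/n$. Define the tuple $B(\xi)$ by $B_le_s=\xi_{l,s}e_{s+1}$. A word of length $p\leq m$ sends $e_s$ to a monomial times $e_{s+p}$. For fixed $s$ and $p$, this monomial determines the word, because the second indices record the positions of the letters.

Write $G(B(\xi))=\sum_vC_v\,v(B(\xi))^\top$, with $C_v=\sum_uc_{u,v}u(\mathbf r)$. Some $C_v$ is nonzero, since $f(\mathbf r,r)=\sum_vC_v\,r\,v(\mathbf r)$. The top part in $\xi$ comes from the longest words $v$ with $C_v\neq0$. These all shift the basis by the same amount, and their monomials are distinct. So the top part is a monomial matrix. The same argument applies to $G'(B(\xi))$.

Similarly, the top part of $F(B(\xi),B(\xi'))$ in $\xi'$ comes from the pairs $(u,v)$ with $c_{u,v}\neq0$ and $v$ of maximal length. The words $u$ in these pairs also have a common length, and distinct pairs give distinct monomials in $\xi,\xi'$. So this top part is a monomial matrix as well.

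By Lemma~\ref{lem:generic}, there are nonzero polynomials $g_0(\xi)$ and $g(\xi,\xi')$ over $\field$ such that $G$ and $G'$ are invertible where $g_0\neq0$, and $F$ is invertible where $g\neq0$. Choose $\field$-points $\xi^1,\xi^2,\ldots$ recursively so that
\begin{enumerate}
\item $g_0(\xi^j)\neq0$,
\item $g(\xi^j,-)$ and $g(-,\xi^j)$ are nonzero polynomials, and
\item $g(\xi^i,\xi^j)\neq0\neq g(\xi^j,\xi^i)$ for all $i<j$.
\end{enumerate}
At each step, it suffices to avoid the zeros of finitely many nonzero polynomials, which is possible as $\field$ is infinite. Set $B^j=B(\xi^j)$.
\end{proof}

\end{document}
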